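# First-Passage Competition in Critical Cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-passage competition on $\mathbb Z^d$, $d\ge2$, when species 1 starts at one vertex of a cone and species 2 starts on the whole exterior. Blair-Stahn showed that species 1 can survive in cones wider than a critical size, and dies out in narrower cones that lie in a half-space. We remove the half-space hypothesis. For log-concave traversal times we then prove extinction in critical convex cones that satisfy a nondegeneracy condition. In the two-type Richardson model with unequal rates, this covers every planar sector and, in every dimension, the cones generated by the limit shape and the round cones about a coordinate axis. We also prove, in every dimension, Benjamini's prediction that the half-space is the critical cone at equal rates. For round cones about a coordinate axis, these results determine exactly which angles and rates allow survival. No curvature assumption on the limit shape is used.

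## 1. Introduction

### 1.1 Overview of First-Passage Competition in Cones

#### 1.1.1 Brief Description of the Process

Fix $d\ge2$. Let $\tau_1$ and $\tau_2$ be two independent families of i.i.d. nonnegative **traversal times** on the edges of $\mathbb Z^d$. We use two conditions on their laws.

- **(EM)** The law has no atoms and has a finite exponential moment.
- **(LC)** The law has a log-concave density.

Condition (LC) implies (EM), and (EM) is assumed throughout. Let $T_i$ be the shortest-path metric defined by $\tau_i$. Its **shape function** is the norm $\mu_i(x)=\lim_n T_i(0,nx)/n$.

Species $i$ starts on a set $A_i$ and needs time $\tau_i(\mathsf e)$ to cross an edge $\mathsf e$. Each vertex $x$ takes, permanently, the type of the first species to reach it, at a time $t(x)$. The process is constructed for infinite starting sets in [Bla12, Section 2.4]. Almost surely every vertex receives exactly one type, and the following hold.

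- **(P1)** A vertex $x$ of type $i$ is joined to $A_i$ by a path of type $i$ vertices that has $\tau_i$-time $t(x)$ and along which $t$ increases.
- **(P2)** If $x$ has type $i$ and $y$ is adjacent to $x$, then $t(y)\le t(x)+\tau_i(\{x,y\})$.

Species 1 **survives** if infinitely many vertices receive type 1. In the **two-type Richardson model** [HP98], $\tau_1$ and $\tau_2$ are exponential with rates $1$ and $\lambda$, so that $\mu_2=\mu_1/\lambda$.

#### 1.1.2 Questions of Interest

By a **cone** we mean a closed set $\mathcal C\subsetneq\mathbb R^d$ that has nonempty interior and is invariant under positive scalings. Let $\operatorname{lat}\mathcal C$ be the connected set of vertices within $\ell^\infty$-distance $1/2$ of $\mathcal C$. In **competition in $\mathcal C$**, we take $A_2=\mathbb Z^d\setminus\operatorname{lat}\mathcal C$ and $A_1=\{z_0\}$ for some $z_0\in\operatorname{lat}\mathcal C$. If $0$ is in the support of $\tau_1$, the possibility of survival does not depend on $z_0$ [Bla12, Theorem 1.9].

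Blair-Stahn defined the **advantage** of species 1 by
$$\operatorname{Adv}(\mathcal C)=\max_{x\ne0}\frac{\operatorname{dist}_{\mu_2}(x,\mathbb R^d\setminus\mathcal C)}{\mu_1(x)}.$$
The cone is called **wide** if the advantage exceeds $1$, **critical** if it equals $1$, and **narrow** otherwise.

**Theorem 1.1 (Wide and narrow cones [Bla12, Theorems 1.12 and 5.12]).** *Suppose that $0$ is in the support of $\tau_1$ and that $\mathcal C$ is homeomorphic to a closed half-space. If $\mathcal C$ is wide, species 1 survives with positive probability. If $\mathcal C$ is narrow and lies in a half-space, species 1 almost surely dies out.*

This leaves open all critical cones, as well as the narrow cones that do not lie in a half-space. Two critical configurations had been treated earlier by Deijfen and Häggström [DH07]. In the Richardson model with equal rates, species 1 dies out against a coordinate half-space and can survive against a coordinate half-line. They recorded Benjamini's prediction that species 1 can survive against every cone about that half-line that is smaller than the half-space.

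For finite starting sets, the main question has been whether unequal rates exclude coexistence [HP98, HP00]. Amir, Elboim and Kozma [AEK26] recently proved this in the plane. That result does not decide critical cones, where the faster species ties to first order with a slower opponent advancing from an infinite set.

### 1.2 Main Results and Organization

For $0<\theta<\pi$, let $\mathcal C_\theta=\{x:x_1\ge|x|\cos\theta\}$ be the round cone of half-angle $\theta$ about $e_1$, and put
$$\lambda_c(\theta)=\operatorname{dist}_{\mu_1}(e_1,\mathbb R^d\setminus\mathcal C_\theta)\big/\mu_1(e_1).$$

**Theorem 1.2 (The full phase diagram in round cones).** *Consider the two-type Richardson model in $\mathcal C_\theta$, in any dimension $d\ge2$. Then $\lambda_c(\theta)<1$ for $\theta<\pi/2$, and $\lambda_c(\theta)=1$ for $\theta\ge\pi/2$.*

1. *If $\theta\le\pi/2$, species 1 survives with positive probability if and only if $\lambda<\lambda_c(\theta)$.*
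2. *If $\theta>\pi/2$, species 1 survives with positive probability if and only if $\lambda\le1$.*

We deduce this from three more general theorems.

#### 1.2.1 Critical Cones (Sections 3–5)

For a norm $\mu$ and a linear functional $\rho$, let $\mu^*(\rho)=\max\{\rho(x):\mu(x)\le1\}$. A **blocking family** for a convex cone $\mathcal C$ consists of linear functionals $\rho_1,\dots,\rho_k$ and a **mean** $\rho=\sum_i\alpha_i\rho_i$, with $\alpha_i>0$ and $\sum_i\alpha_i=1$, such that
$$\rho_i\ge0\text{ on }\mathcal C,\qquad\mu_2^*(\rho_i)=1,\qquad\mu_1^*(\rho)=\operatorname{Adv}(\mathcal C).$$
Its **rank** is the dimension of the span of the $\rho_i$. Every convex cone has a blocking family (Lemma 5.1). The level sets of the $\rho_i$ are flat fronts of species 2, and rank $d$ means that these fronts close in on species 1 from all sides.

**Theorem 1.3 (Extinction in critical cones).** *Suppose that $\tau_1$ and $\tau_2$ satisfy (LC). Let $\mathcal C$ be a critical convex cone with a blocking family of rank $d$ whose mean satisfies $\mu_2^*(\rho)<1$. Then species 1 almost surely dies out.*

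The condition $\mu_2^*(\rho)<1$ is automatic when species 1 is faster in every direction.

**Corollary 1.4 (Three classes of critical cones).** *Suppose that $\tau_1$ and $\tau_2$ satisfy (LC). Species 1 almost surely dies out in a critical cone $\mathcal C$ in each of the following cases.*

1. *$\mathcal C=\mathcal C_\theta$ with $\theta<\pi/2$.*
2. *$d=2$, $\mathcal C$ is a sector, and $\mu_1(x)<\mu_2(x)$ for all $x\ne0$.*
3. *$\mu_2=\mu_1/\lambda$ with $\lambda<1$, and $\mathcal C$ is generated by a $\mu_1$-ball of radius $\lambda$ centered at a $\mu_1$-unit vector.*

Thus, in the planar Richardson model with unequal rates, species 1 can survive in a sector if and only if the sector is wide. Part 3 supplies the critical thickness omitted from [Bla12, Theorem 5.20].

We do not settle every critical cone. For $d\ge3$ and unequal rates, the question remains open when all blocking families have rank less than $d$, as for a wedge between two hyperplanes. Round cones with a tilted axis are covered only when they meet the hypotheses of Theorem 1.3, and that theorem does not treat nonconvex cones.

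The difficulty in Theorem 1.3 is that species 2 may lag behind its deterministic front, and the size of this delay is unknown. We prove a dichotomy that holds along a sequence of scales. Either the random fluctuations of species 2 can overcome any fixed multiple of the delay, or the delay is at most a small power of the scale. In the first case species 2 closes off the cone. In the second, species 1 is confined to a tube too thin for it to keep pace.

#### 1.2.2 Narrow Cones (Section 2)

**Theorem 1.5 (Extinction in all narrow cones).** *Under (EM), species 1 almost surely dies out in every narrow cone.*

#### 1.2.3 Equal Speeds (Section 6)

**Theorem 1.6 (Survival beyond the half-space).** *Suppose that $\tau_1$ and $\tau_2$ have the same law, which satisfies (LC) and has $0$ in its support. Then species 1 survives with positive probability in $\mathcal C_\theta$ for every $\theta>\pi/2$.*

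The proof shows that the shape function is differentiable at $e_1$. For exponential times in $d=2$, differentiability was announced in [Ope26], and the planar case of Theorem 1.6 follows from that result and the method of [DaH14].

Corollary 1.4 and Theorem 1.2 are proved in Section 7.

### 1.3 Basic Definitions and Notation

We write $|x|$ for the Euclidean norm, $|B|$ for cardinality, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. For $B\subseteq\mathbb Z^d$, the set $jB$ is the sum $B+\dots+B$ with $j$ terms. Points of $\mathbb R^d$ are rounded to vertices where necessary. The constants $c,C>0$ may change from line to line.

In statements about one species we write $\tau,T,\mu$. Geodesics exist almost surely, and subadditivity gives $\mathbf E\,T(0,x)\ge\mu(x)$. If $\mu^*(\rho)=1$, the **excess** of a path $\gamma$ from $y$ to $y'$ is
$$X(\gamma)=\tau(\gamma)-\rho(y'-y).$$
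We also put $X(y,y')=T(y,y')-\rho(y'-y)$. This quantity satisfies the triangle inequality and has nonnegative mean.

## 2. Extinction in Narrow Cones

We begin with a uniform version of the Shape Theorem that is used throughout.

**Lemma 2.1 (Uniform shape estimate).** *Let $\epsilon,b>0$. Almost surely, for all large $n$,*
$$|T(x,y)-\mu(y-x)|\le\epsilon|y-x|+n^b\qquad\text{whenever }|x|,|y|\le n^2.$$
*Consequently, a geodesic between points $x,y$ of norm $O(n)$ stays within distance $C|x-y|+o(n)$ of $x$.*

*Proof.* The large deviations estimate [GM08, Proposition 2.1] gives
$$\Pr\{|T(0,x)-\mu(x)|>\epsilon|x|\}\le Ce^{-c|x|}.$$
This handles pairs with $|x-y|\ge c'n^b$. For closer pairs, with $c'$ small, we have $\mu(y-x)\le n^b$, and a fixed shortest lattice path has time at most $n^b$ except with probability $Ce^{-cn^b}$. A union bound and the Borel–Cantelli lemma give the first statement. The second follows by applying the first to $x$ and the successive vertices of the geodesic. ∎

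The next proof replaces the spiral construction of [HP00] with a homogeneity argument.

*Proof of Theorem 1.5.* Work on the event that Lemma 2.1 holds for $\tau_1$, $\tau_2$ and $\tau_1+\tau_2$, for all rational $\epsilon,b$. Let $F$ be the closure of $\mathbb R^d\setminus\mathcal C$, and define
$$\phi(x)=\limsup_{r\to\infty}t(rx)/r.$$
By (P2) and Lemma 2.1,
$$|t(rx)-t(ry)|\le Cr|x-y|+o(r),\tag{2.1}$$
uniformly on compact sets. Hence $\phi$ is Lipschitz, positively homogeneous, and zero on $F$. The set $U=\{\phi<\mu_1\}$ is open and contains $F\setminus\{0\}$.

Let $x\in U$. By (2.1), there is a ball $N_x$ about $x$ such that, for all large $r$, every vertex $y\in rN_x$ has $t(y)<T_1(z_0,y)$. By (P1), these vertices have type 2. If $x',x''$ are close enough to $x$, then for large $r$ the $T_2$-geodesic between $rx'$ and $rx''$ stays in $rN_x$. Property (P2) then gives
$$|\phi(x')-\phi(x'')|\le\mu_2(x'-x'').\tag{2.2}$$
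Taking $x'=x$ and $x''=(1+s)x$ with $s$ small shows that $\phi\le\mu_2$ on $U$, and hence on $\overline U$.

We claim that every $x\in\overline U\setminus\{0\}$ lies in $U$. Let $y$ be a $\mu_2$-closest point of $F$ to $x$. If $y=0$, narrowness gives $\phi(x)\le\mu_2(x)<\mu_1(x)$.

If $y\ne0$, then $y\in U$. Suppose the segment from $y$ to $x$ first leaves $U$ at $z$. By (2.2),
$$\phi(z)\le\mu_2(z-y)=\operatorname{dist}_{\mu_2}(z,F).$$
This distance is positive, so $z\ne0$, and by narrowness it is less than $\mu_1(z)$. Thus $z\in U$, a contradiction. The claim follows.

Since $\mathbb R^d\setminus\{0\}$ is connected, it equals $U$. Finitely many balls $N_x$ cover the unit sphere, so all vertices far from the origin have type 2. ∎

## 3. Estimates for Log-Concave Traversal Times

This section concerns one species satisfying (LC). We first prove three distributional estimates, and then show that paths of small excess cannot be rare.

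### 3.1 Upper Tails, Lower Tails, and Thin Tubes

**Lemma 3.1 (The upper tail).** *For each $p\ge1$ there is $\kappa>0$ with the following property. Let $Z=\inf_{\gamma\in\Gamma}\tau(\gamma)-m$, where $\Gamma$ is a nonempty family of finite paths and $m$ is a constant. If $\mathbf EZ\ge0$, then*
$$\Pr\{Z\ge0\}\ge e^{-1}\qquad\text{and}\qquad\Pr\{Z\ge\kappa\|Z^+\|_p\}\ge e^{-2}.$$

*Proof.* For finite $\Gamma$, the variable $Z$ is a concave function of finitely many traversal times. Marginals of log-concave functions are log-concave [Pré73], so $S(t)=\Pr\{Z\ge t\}$ is log-concave. The same holds for general $\Gamma$ by a decreasing limit.

The variable $S(Z)$ stochastically dominates a uniform variable on $[0,1]$. Jensen's inequality therefore gives
$$\log S(0)\ge\log S(\mathbf EZ)\ge\mathbf E\log S(Z)\ge-1.$$
If $S(t)<e^{-2}$, then $t>0$, and concavity gives $S(ut)\le e^{-u}$ for $u\ge1$. It follows that $\|Z^+\|_p\le C_pt$. Take $\kappa=1/(2C_p)$. ∎

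The next lemma is proved in Appendix A.

**Lemma 3.2 (Gaussian representation).** *We may write $\tau(\mathsf e)=\psi(g_{\mathsf e})$, where the $g_{\mathsf e}$ are independent standard Gaussians, $\psi$ is $C^1$ with $\psi'>0$, and $\psi(g)-C_0g^2$ is concave for some $C_0\ge0$.*

Reverse concentration for convex functions of Gaussians is studied in [Val19] through Ehrhard's inequality. Passage times are only semiconcave in the variables $g_{\mathsf e}$, and we use Föllmer's drift instead.

**Lemma 3.3 (Amplification of the lower tail).** *Given $\epsilon\in(0,1)$ and $A\ge1$, there are $c,C>0$ such that the following holds for all $x\in\mathbb Z^d$, $t\in\mathbb R$ and $s\ge0$. If*
$$\Pr\{T(0,x)\le t\}\ge\epsilon\qquad\text{and}\qquad\Pr\{T(0,x)\ge t+s\}\ge\epsilon,$$
*then $\Pr\{T(0,x)\le t-As+C\}\ge c$.*

*Proof.* Let $f(g)\ge T(0,x)$ be the passage time restricted to a finite box, chosen so large that $\Pr\{f\le t\}\ge\epsilon/2$. Since $f$ is a minimum over self-avoiding paths, $f(g)-C_0|g|^2$ is concave. Hence
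$$f(g+(A+1)u)\le f(g+u)+A\big(f(g+u)-f(g)\big)+C_0A(A+1)|u|^2.\tag{3.1}$$

Let $\nu_0$ be the standard Gaussian measure and let $\operatorname{Ent}$ denote relative entropy with respect to $\nu_0$. We use two facts from [Leh13]. If $W$ is a Brownian motion and $(u_r)$ is adapted, then the law of $W_1+\int_0^1u_r\,dr$ has entropy at most $\frac12\mathbf E\int_0^1|u_r|^2dr$. Conversely, every law of finite entropy has such a representation with equality.

Apply the second fact to $\nu_0(\,\cdot\mid f\le t)$, and put $U=\int_0^1u_r\,dr$. Then $f(W_1+U)\le t$ almost surely, and $\mathbf E|U|^2\le2\log(2/\epsilon)$. With probability at least $\epsilon/2$, both $f(W_1)\ge t+s$ and $|U|^2\le4\epsilon^{-1}\log(2/\epsilon)$.

Let $\nu$ be the law of $W_1+(A+1)U$. By (3.1), the set $E=\{f\le t-As+C\}$ has $\nu(E)\ge\epsilon/2$ for a suitable $C$. By the first fact, $\operatorname{Ent}\nu\le(A+1)^2\log(2/\epsilon)$. The entropy inequality
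$$\nu(E)\log\frac1{\nu_0(E)}\le\operatorname{Ent}\nu+\log2$$
now bounds $\nu_0(E)$ from below. ∎

The following is an instance of the change of measure method of [Cha19].

**Lemma 3.4 (Passage times in thin tubes do not concentrate).** *Let $n\to\infty$ along a sequence, and let $w=w_n\ge1$ satisfy $w^{d+1}=o(n)$. Let $\Gamma_n$ be a nonempty family of self-avoiding paths, each with at least $cn$ edges, all contained in a set of $O(nw^{d-1})$ vertices. Put $Y_n=\min_{\gamma\in\Gamma_n}(\tau(\gamma)-m(\gamma))$, where $m$ is deterministic. Then for every fixed $A$,*
$$\sup_t\Pr\{t<Y_n\le t+Aw\}\to0.$$

*Proof.* Choose $L$ so that $\Pr\{|g|>L\}$ is sufficiently small. By a union bound over paths, with probability tending to $1$, every path in $\Gamma_n$ has at least $cn/3$ edges with $|g_{\mathsf e}|\le L$.

Increase each relevant $g_{\mathsf e}$ by $Cw/n$, and let $Y_n'$ be the new minimum. Since $\psi'$ is bounded below on $[-L,L+1]$, a large $C$ gives $Y_n'\ge Y_n+Aw$ with probability tending to $1$. The total variation distance between the two Gaussian vectors is $O\big((w/n)(nw^{d-1})^{1/2}\big)=o(1)$. Thus, uniformly in $t$,
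$$\Pr\{Y_n\le t+Aw\}\le\Pr\{Y_n'\le t+Aw\}+o(1)\le\Pr\{Y_n\le t\}+o(1).\qquad∎$$

### 3.2 Paths of Small Excess

The next lemma is a skeleton count in the manner of Alexander [Ale97].

**Lemma 3.5 (Fast paths are not rare).** *Let $\mu^*(\rho)=1$ and $h\ge\max_j|\rho(e_j)|$. Let $B\subset\mathbb Z^d$ be a finite symmetric set containing $0$ and the unit vectors, with $|7B|\le L|B|$. Call a path $\gamma$ from $y$ to $y'$ **fast** if*
$$X(\gamma)\le-h,\qquad\text{or}\qquad X(\gamma)\le h\ \text{ and }\ y'-y\notin B.$$
*Then $4B$ contains a fast path with probability at least $(4L)^{-4}$.*

*Proof.* Suppose that this probability, $\pi$, is less than $(4L)^{-4}$. Choose a maximal set of centers $z\in\mathbb Z^d$, including $0$, for which the sets $z+B$ are disjoint. Assign to each vertex $y$ a center $z$ with $y\in z+2B$, assigning $0$ to itself.

Cut a self-avoiding path from $0$ into pieces. A piece ends as soon as its excess is at most $-h$ or its displacement leaves $B$. Every completed piece has excess at least $-2h$, and a completed piece that is not fast has excess greater than $h$. The remainder of the path has excess greater than $-h$.

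A piece whose first vertex has center $z$ lies in $z+4B$. The next center lies in $z+6B$, so there are at most $|7B|/|B|\le L$ choices for it.

The pieces are edge-disjoint. By the van den Berg–Kesten inequality [BK85], the probability that some path has at least $N/4$ fast pieces among its first $N$ is at most
$$L^N2^N\pi^{N/4}\le2^{-N}.$$
So almost surely, for all large $N$, every self-avoiding path from $0$ with $N$ completed pieces has excess at least $Nh/4-h$. This gives $X(0,x)\ge c|x|$ for all large $x$. That contradicts the Shape Theorem in a direction where $\rho=\mu$. ∎

## 4. Comparing Random and Nonrandom Fluctuations

This section proves the dichotomy behind Theorem 1.3. Bounds on nonrandom fluctuations in terms of random ones go back to [Ale97]; see also [ADH15]. Comparisons without logarithmic losses were developed for rotationally invariant models in [BSS23, AB26], using chaining in boxes adapted to the curvature of the ball. Those ideas, including the use of record scales in [BSS23], motivate our argument. Since no curvature is available here, we replace the boxes by balls of a length function defined from the passage times themselves.

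### 4.1 Setup and Statement

Let $\tau$ satisfy (LC), and fix functionals $\rho_1,\dots,\rho_k$ with $\mu^*(\rho_i)=1$ and excesses $X_i$. Set
$$a=\frac1{4d},\qquad D=\frac{kd+2}{a},\qquad p=2D.$$
For real $m,s\ge0$, define the **delay** $\Delta_i$ and the scale $Q$ by
$$\Delta_i(m)=\inf\big\{\|(T(0,x)-m)^+\|_p:x\in\mathbb Z^d,\ \rho_i(x)\ge m\big\},\qquad Q(s)=s^a+\max_i\sup_{m\le s}\Delta_i(m).$$
Each $\Delta_i$ is subadditive and is $O(m+1)$. Hence $Q$ is finite, nondecreasing and subadditive, with $Q(0)=0$.

**Theorem 4.1 (Small delay or large fluctuations).** *At least one of the following holds.*

1. *$Q(n)\le2n^a$ for infinitely many integers $n$.*
2. *There are an index $i$, an infinite set of integers $n$, and vertices $x_n$ with $\mu(x_n)\le n$, such that along this set*
$$\liminf_n\Pr\{X_i(0,x_n)\le-AQ(n)\}>0\qquad\text{for every }A.$$

### 4.2 Regular Scales

For $x\in\mathbb Z^d$ and $q>0$, put
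$$f_i(x)=\|X_i(0,x)^+\|_p,\qquad V_i(q)=\{x\in\mathbb Z^d:f_i(x)+Q(\mu(x))\le q\}.$$
Let $n(q)$ be the least integer $n$ with $Q(n)>q$. We have $V_i(q)+V_i(q')\subseteq V_i(q+q')$, and $V_i(q)=\{0\}$ for small $q$.

The product $N(q)=n(q)\prod_i|V_i(q)|$ is at least $1$. Since $Q(s)\ge s^a$, it is $o(q^D)$ as $q\to\infty$. Call $q$ **regular** if
$$N(q)\le2\delta^{-D}N(\delta q)\qquad\text{for all }0<\delta\le1.\tag{4.1}$$
There are arbitrarily large regular values. Indeed, choose $q\in(0,R]$ at which $N(q)q^{-D}$ is at most twice its infimum over that interval, and let $R\to\infty$. The factors of $N$ are nondecreasing, so at a regular $q$ each factor separately satisfies (4.1).

Fix $i$ and drop it from the notation. For regular $q$, put $r=q/80$ and $B=V(r)-V(r)$. Ruzsa's triangle inequality gives $|S||S-S|\le|S+S|^2$ for finite $S\subset\mathbb Z^d$ [TV06, Chapter 2]. Taking $S=V(7r)$, we obtain
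$$|7B|\le\frac{|V(q)|^2}{|V(r)|}\le L|V(r)|,\qquad L=4\cdot80^{2D}.\tag{4.2}$$
In particular, $|7B|\le L|B|$, and $|7B|\le2L\delta^{-D}|V(\delta q)|$ for $0<\delta\le1$.

The fast path supplied by Lemma 3.5 has random endpoints. We make them deterministic by an averaged chaining argument, in the spirit of [GRR70].

**Lemma 4.2 (Fixing the endpoints).** *For every $\eta>0$ there is $\epsilon>0$ with the following property. For all large regular $q$, with $h=\eta q$, some $x\in10B$ satisfies one of:*

- *(a) $\Pr\{X(0,x)\le-h/2\}\ge\epsilon$;*
- *(b) $x\notin V(r)$ and $\Pr\{X(0,x)\le2h\}\ge\epsilon$.*

*Proof.* By Lemma 3.5, $4B$ contains a fast path with probability at least $\pi_0=(4L)^{-4}$. Let $y,y'$ be the endpoints of one, chosen by a fixed rule. Put $y=y'=0$ if there is none.

Let $\delta\le1/320$ and $r_j=2^{-j}\delta q$ for $j\ge0$. Choose $U_j$ uniformly in $V(r_j)$, independently of each other and of $\tau$. Then $U_j=0$ for all large $j$. The sum $S_j=\sum_{l\ge j}U_l$ lies in $V(2r_j)\subseteq B$, and takes each value with probability at most $1/|V(r_j)|$. By the triangle inequality,
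$$X(y-S_0,y)^+\le\sum_{j\ge0}X(y-S_{j+1}-U_j,\ y-S_{j+1})^+.$$
Given $\tau$, Jensen's inequality bounds the mean of the $j$th term by
$$M_j=\Bigg(\frac1{|V(r_{j+1})|\,|V(r_j)|}\sum_{w\in5B}\ \sum_{u\in V(r_j)}\big(X(w-u,w)^+\big)^p\Bigg)^{1/p}.$$
Since $f(u)\le r_j$ on $V(r_j)$ and $p=2D$, (4.2) gives
$$\mathbf EM_j\le r_j\big(|5B|/|V(r_{j+1})|\big)^{1/p}\le C(2^{-j}\delta)^{1/2}q.$$

Let $S_0'$ be an independent copy of $S_0$, and put $z=y-S_0$ and $z'=y'+S_0'$. Applying the same estimate at $y'$ gives
$$\mathbf E\big[X(z,y)^++X(y',z')^+\big]\le C\delta^{1/2}q.$$
Choose $\delta$, depending on $\eta$ but not on $q$, so that this is at most $\pi_0h/4$. With probability at least $\pi_0/2$, a fast path then exists and the two connections have total excess at most $h/2$.

If $z'-z\in V(r)$, then $y'-y\in V(r)-V(4\delta q)\subseteq B$. Therefore, with probability at least $\pi_0/2$,
$$X(z,z')\le-h/2,\qquad\text{or}\qquad X(z,z')\le2h\ \text{ and }\ z'-z\notin V(r).\tag{4.3}$$
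Given $\tau$, the pair $(z,z')$ takes each value in $(5B)^2$ with probability at most $|V(\delta q)|^{-2}$. So some deterministic pair in $(5B)^2$ satisfies (4.3) with probability at least
$$\frac{\pi_0}2\cdot\frac{|V(\delta q)|^2}{|5B|^2}.$$
By (4.2), this is bounded below independently of $q$. Take $x$ to be the difference of that pair. ∎

### 4.3 Proof of Theorem 4.1

Let $\kappa$ be the constant of Lemma 3.1, and fix a small $\eta>0$, to be specified below. Let $q$ be large and regular, and put $n=n(q)$, so that $q<Q(n)\le2q$. For each $i$, take $x$ from Lemma 4.2. Since $x\in10B$,
$$Q(\mu(x))\le20r=q/4,\tag{4.4}$$
and in particular $\mu(x)<n$.

Say that $i$ *fluctuates at $q$* if (a) holds, or if (b) holds and $\kappa f(x)\ge3h$. Lemma 3.1 gives $\Pr\{X(0,x)\ge0\}\ge e^{-2}$ in the first case, and $\Pr\{X(0,x)\ge3h\}\ge e^{-2}$ in the second. In both cases Lemma 3.3 applies with a gap $s\ge h/2$, and gives
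$$\Pr\{X(0,x)\le2h-Ah/2+C_A\}\ge c_A>0\qquad\text{for every }A\ge1.$$
If some $i$ fluctuates at arbitrarily large regular $q$, we obtain Part 2.

Otherwise, for all large regular $q$ and every $i$, we have $x\notin V(r)$ and $f(x)\le3\eta q/\kappa$. For small $\eta$, this forces $Q(\mu(x))>q/160$. By (4.1) and subadditivity,
$$\mu(x)+1\ge n(q/160)\ge\tfrac12\,160^{-D}n,\qquad\mu(x)+1\ge\frac q{160\,Q(1)}.$$
Also $\mu(x)-\rho(x)\le\mathbf EX(0,x)\le f(x)$. By the second bound, this is at most $\mu(x)/2$ if $\eta$ is small and $q$ is large. By the first bound, $\rho(x)\ge c_0n$, where $c_0=160^{-D}/8$.

Write any $m\le n$ as $j\rho(x)+m'$, with an integer $0\le j\le1/c_0$ and $0\le m'<\rho(x)\le\mu(x)$. Since $\Delta(\rho(x))\le f(x)$, subadditivity and (4.4) give
$$\Delta(m)\le\frac{f(x)}{c_0}+Q(\mu(x))\le\frac{3\eta q}{\kappa c_0}+\frac q4\le\frac q2,$$
provided $\eta\le\kappa c_0/12$. This holds for every $i$, so $q<Q(n)\le n^a+q/2$. Hence $q/2<n^a$ and $Q(n)\le2n^a$, which is Part 1. ∎

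## 5. Extinction in Critical Cones

### 5.1 The Geometry of Blocking Families

For a convex cone $\mathcal C$, let $\mathcal R$ be the compact set of linear functionals $\sigma$ with $\sigma\ge0$ on $\mathcal C$ and $\mu_2^*(\sigma)=1$.

**Lemma 5.1 (Dual formula for the advantage).** *We have*
$$\operatorname{dist}_{\mu_2}(x,\mathbb R^d\setminus\mathcal C)=\Big(\min_{\sigma\in\mathcal R}\sigma(x)\Big)^+,\qquad\operatorname{Adv}(\mathcal C)=\min_{\sigma\in\operatorname{conv}\mathcal R}\mu_1^*(\sigma).$$
*In particular, $\mathcal C$ has a blocking family.*

*Proof.* The complement of $\mathcal C$ is the union of the half-spaces $\{\sigma<0\}$, $\sigma\in\mathcal R$. This gives the first formula. Hence
$$\operatorname{Adv}(\mathcal C)=\max_{\mu_1(x)\le1}\ \min_{\sigma\in\operatorname{conv}\mathcal R}\sigma(x),$$
and the minimax theorem gives the second. ∎

Now assume the hypotheses of Theorem 1.3. Choose $v$ attaining the advantage, with $\mu_1(v)=1$. Then $\rho_i(v)\ge1$ for all $i$, while $\rho(v)\le1$. So $\rho_i(v)=\rho(v)=1$ for all $i$.

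Call $\rho(x)$ the **level** of $x$, and put $x^\perp=x-\rho(x)v$. At a nonzero point of $\ker\rho$, the values of the $\rho_i$ have weighted mean zero and, by the rank condition, are not all zero. By compactness there is $c_1>0$ with
$$\min_i\rho_i(x)\le\rho(x)-c_1|x^\perp|\qquad\text{for all }x.\tag{5.1}$$

Let
$$P=\{x\in\mathbb Z^d:\min_i\rho_i(x)>0\},\qquad K=\mathbb Z^d\setminus P.$$
By (5.1), $|x|\le C\rho(x)$ on $P$. After translating the initial configuration by a lattice vector near a large multiple of $v$, we may assume that $K\subseteq A_2$.

Define $a,p,Q$ as in Section 4, using $\tau_2$ and $\rho_1,\dots,\rho_k$. If $\rho_i(x)\ge\rho_i(y)$, then $y-x\in K$. Therefore
$$\big\|\big(T_2(K,y)-\rho_i(y)\big)^+\big\|_p\le Q(\rho_i(y))\qquad\text{whenever }\rho_i(y)\ge0.\tag{5.2}$$

### 5.2 Proof of Theorem 1.3

Let $H=\{x\in\mathbb Z^d:\rho(x)\ge0\}$. Let $s_n$ be the least $\tau_1$-time of a path in $H$ from $0$ to level at least $n$. Define a cross-section and the time at which species 2 alone would cover it:
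$$\Sigma_n=\{y\in P:n\le\rho(y)\le n+\max_j|\rho(e_j)|\},\qquad M_n=\max_{y\in\Sigma_n}T_2(K,y).$$
The variables $s_n$ and $M_n$ are independent.

Fix a path in $H$ from $0$ to $z_0$, and let $J$ be its $\tau_1$-time. All type 1 vertices lie in $P\subseteq H$, so (P1) gives
$$s_m\le J+t(z)\qquad\text{if $z$ has type 1 and }\rho(z)\ge m.\tag{5.3}$$
If species 1 survives, then $\Sigma_n$ contains a type 1 vertex for all large $n$. **Suppose, for a contradiction, that survival has positive probability.**

**Claim 1.** *$\mathbf Es_n\ge n$ for all $n$.*

*Proof.* This is the renewal argument for cylinder times from [HW65]. An optimal path for $s_n$ can be selected using only edges with an endpoint below level $n$. From its endpoint $y$, repeat the construction in $y+H$. This uses none of the earlier edges, so it gives an independent copy of $s_n$.

After $j$ repetitions we reach level at least $jn$. Since $\rho\le\mu_1$, the Shape Theorem shows that this takes time at least $(1-o(1))jn$. The law of large numbers gives the claim. ∎

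A geodesic of species 2 may be blocked by species 1. The next claim handles this. Put $b=a/2$.

**Claim 2.** *There is $c_2>0$ such that almost surely, for all large $n$, the following holds. For every type 1 vertex $y$ with $\rho(y)\le2n$, there is a type 1 vertex $z$ with*
$$t(z)-\rho(z)+c_2|y-z|\le T_2(K,y)-\rho(y)+n^b.\tag{5.4}$$
*Moreover $|y-z|=o(n)$, uniformly in $y$. If $y\in\Sigma_n$, then $s_n\le T_2(K,y)+4n^b$.*

*Proof.* Let $z$ be the first type 1 vertex on a $T_2$-geodesic from $K$ to $y$. All earlier vertices have type 2, so (P2) gives
$$t(z)+T_2(z,y)\le T_2(K,y).$$
Lemma 2.1 gives $T_2(K,y)\le\min_i\rho_i(y)+o(n)\le\rho(y)+o(n)$, and hence $|z|=O(n)$.

Since $\mu_2^*(\rho)<1$, there is $c_2>0$ with $\mu_2(x)\ge\rho(x)+2c_2|x|$ for all $x$. By Lemma 2.1,
$$T_2(z,y)\ge\rho(y-z)+c_2|y-z|-n^b,$$
which proves (5.4). Since $t(z)\ge T_1(z_0,z)\ge\rho(z)-o(n)$, (5.4) gives $|y-z|=o(n)$.

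Let $y\in\Sigma_n$. If $\rho(z)\ge n$, the last statement follows from (5.3). Otherwise put $j=n-\rho(z)\le C|y-z|$. Choose a vertex $z'$ of level at least $n$ within bounded distance of $z+jv$. By Lemma 2.1,
$$T_1(z,z')\le j+c_2|y-z|+2n^b,$$
and the geodesic stays within distance $o(n)$ of $z$, so it lies in $H$. Thus $s_n\le J+t(z)+T_1(z,z')$. Now apply (5.4) and $\rho(y)\ge n$. ∎

By Claim 2, $\limsup_n(s_n-M_n)/n^a\le0$ almost surely on the survival event. Changing finitely many traversal times changes $s_n-M_n$ by a bounded amount. By Kolmogorov's zero–one law, the inequality therefore holds almost surely. In particular,
$$\Pr\{s_n\ge M_n+n^a\}\to0.\tag{5.5}$$

Choose vertices $o_n$ within bounded distance of $nv$, with $\rho_i(o_n)\ge n$ for all $i$.

**Claim 3.** *There is $L$ such that, for all large $n$, the following event $F_n$ has probability at least $1/2$: every $y\in\Sigma_n$ satisfies*
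$$T_2(K,y)\le n-Q(n)\qquad\text{or}\qquad T_2(o_n,y)\le LQ(n).$$

*Proof.* By Lemma 2.1, with probability tending to $1$, we have $T_2(y,y')\le C|y-y'|+n^b$ for all vertices considered below. Let $L_0$ be large, and let $R=2^jL_0Q(n)$ with $j\ge0$.

The set $\{y\in\Sigma_n:R\le|y^\perp|<2R\}$ has diameter $O(R)$. For a small fixed $\epsilon$, it therefore contains an $\epsilon R$-net whose size is bounded independently of $R$. By (5.1), each net point has $0<\min_i\rho_i(y)\le n-3c_1R/4$. By (5.2) and Markov's inequality, all net points satisfy
$$T_2(K,y)\le n-c_1R/2$$
except with probability $CQ(n)/R$. When they do, every point of the set satisfies $T_2(K,y)\le n-c_1R/4\le n-Q(n)$.

The exceptional probabilities sum over $j$ to at most $1/4$ if $L_0$ is large. The remaining points have $|y^\perp|<L_0Q(n)$, and satisfy the second inequality for a suitable $L$. ∎

**Claim 4.** *Part 1 of Theorem 4.1 holds, and $\|(s_n-n)^+\|_p\le CQ(n)$ for all integers $n\ge0$.*

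*Proof.* Suppose that Part 2 holds, with index $i$ and vertices $x_n$. Then $0\le\rho_i(o_n-x_n)\le3n$. Consider $F_n$ and the two events
$$\big\{T_2(K,o_n-x_n)\le\rho_i(o_n-x_n)+6Q(n)\big\},\qquad\big\{T_2(o_n-x_n,o_n)\le\rho_i(x_n)-(L+8)Q(n)\big\}.$$
The first has probability at least $1/2$, by (5.2). The second has probability bounded below along the sequence, by Part 2.

All three events are decreasing in $\tau_2$. By the Harris inequality, their intersection has probability bounded below. On the intersection, $M_n\le n-Q(n)$ for large $n$. Independently, $s_n\ge n$ with probability at least $e^{-1}$, by Claim 1 and Lemma 3.1. This contradicts (5.5), so Part 1 holds.

In the same way, $F_n$ and (5.2) at $o_n$ give $\Pr\{M_n\le n+(L+5)Q(n)\}\ge1/4$ for large $n$. If $\kappa\|(s_n-n)^+\|_p\ge(L+6)Q(n)$ for infinitely many $n$, then Lemma 3.1 again contradicts (5.5). ∎

From now on let $n\to\infty$ through integers with $Q(n)\le2n^a$, and put $w=n^{2a}$.

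**Claim 5.** *With probability tending to $1$,*
$$s_m\ge m-2w\qquad\text{for all integers }0\le m\le n,\tag{5.6}$$
$$T_2(K,y)\le\rho(y)-c_1|y^\perp|+w\qquad\text{for all }y\in P\text{ with }\rho(y)\le n.\tag{5.7}$$

*Proof.* By (5.1) and (5.2), the probability that (5.7) fails is $O(n^{d-ap})=o(1)$.

By Claim 4, for large $n$ we have $\Pr\{s_j\le j+w\}\ge1/2$ for every $j\le n$. Stop at the first $m$ for which (5.6) fails, and continue as in Claim 1 with an independent copy of $s_{n-m}$. With conditional probability at least $1/2$, this gives $s_n\le n-w$. So (5.6) fails with probability at most
$$2\Pr\{s_n\le n-w\}\le\frac2w\,\mathbf E(s_n-n)^-\le\frac2w\,\mathbf E(s_n-n)^+=O(n^{-a}).$$
The last two steps use Claims 1 and 4. ∎

We now finish the proof. Suppose that species 1 survives, that (5.6) and (5.7) hold, and that $n$ is large. Let $y$ be a type 1 vertex of level at most $3n/4$, and take $z$ from Claim 2. Then $\rho(z)\le n$, so (5.3) and (5.6) give $t(z)-\rho(z)\ge-3w$. On the other hand, (5.4) and (5.7) give
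$$t(z)-\rho(z)+c_1|y^\perp|\le2w.$$
Therefore
$$|y^\perp|\le5w/c_1\qquad\text{and}\qquad t(z)\le\rho(z)+2w.\tag{5.8}$$

Apply this to a type 1 vertex $y\in\Sigma_{\lfloor n/2\rfloor}$. The corresponding $z$ has level $n/2+o(n)$, and every vertex on its path from (P1) is infected by time $n/2+o(n)$. By (5.3) and (5.6), these vertices have level at most $3n/4$. By (5.8), they all lie in the tube
$$\{x\in\mathbb Z^d:0\le\rho(x)\le n,\ |x^\perp|\le5w/c_1\}.$$

Let $Y_n$ be the minimum of $\tau_1(\gamma)-\rho(x)$ over self-avoiding paths $\gamma$ in this tube from $0$ to a vertex $x$ of level at least $n/3$. Prefixing the fixed path from $0$ to $z_0$ and erasing loops gives $Y_n\le3w$. By (5.6), $Y_n>-3w$. Hence
$$\liminf_n\Pr\{-3w<Y_n\le3w\}\ge\Pr\{\text{species 1 survives}\}>0.$$
But $w^{d+1}=n^{(d+1)/(2d)}=o(n)$, so this contradicts Lemma 3.4. This completes the proof of Theorem 1.3. ∎

## 6. Competition with Equal Speeds

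### 6.1 Differentiability in the Coordinate Direction

The planar differentiability proof of [Ope26], as presented in [JRS26], uses crossings of thin tubes, a characteristic length controlled by a change of measure, and a van den Berg–Kesten path count. Our proof has the same three ingredients. It treats only the direction $e_1$, but works in every dimension.

**Theorem 6.1 (No corner on the axis).** *Under (LC), the only linear functional $\sigma\le\mu$ with $\sigma(e_1)=\mu(e_1)$ is $\sigma(x)=\mu(e_1)x_1$.*

*Proof.* Scale $\tau$ so that $\mu(e_1)=1$. Symmetry and convexity give $\mu(x)\ge|x_1|$. The maximum of $\sigma(e_2)$ over the functionals in question is the directional derivative
$$\beta=\lim_{M\to\infty}\big(\mu(Me_1+e_2)-M\big)\ge0.$$
By symmetry it suffices to show that $\beta=0$, so suppose that $\beta>0$. Averaging a maximizer over reflections in the coordinates $3,\dots,d$ shows that
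$$\sigma(x):=x_1+\beta x_2\le\mu(x).$$

In this proof the level of $x$ is $x_1$. For a positive integer $w$, let $\Pi_w$ be the lattice tube $\mathbb Z\times[-w,w]^{d-1}$. Let $Y(m,w)$ be the minimum of $\tau(\gamma)-m$ over paths in $\Pi_w$ from level $0$ to level $m$ whose other vertices lie strictly between these levels. Put $Y(0,w)=0$, and define
$$\ell(w)=\inf\big\{m\ge1:\Pr\{Y(m,w)\le w\}<0.9\big\}.$$

**Claim 1.** *$\ell(w)\le w^{d+2}$ for all large $w$.*

*Proof.* Otherwise, put $m=w^{d+2}$ along a sequence of counterexamples. For any fixed $A$, Lemma 3.4 gives $\Pr\{Y(m,w)\le-Aw\}\ge1/2$ when $w$ is large.

Among the disjoint tubes $\Pi_w+(2w+1)je_2$, $j\ge0$, take the first for which this event occurs. Its index has mean at most $1$. Join $0$ and $me_1$ to the ends of its optimal crossing by shortest lattice paths in the hyperplanes $x_1=0$ and $x_1=m$. The edges in these hyperplanes are independent of all the crossings. Hence
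$$\mathbf E\,T(0,me_1)\le m-Aw+Cw,$$
with $C$ independent of $A$. For $A>C$ this contradicts $\mathbf E\,T(0,me_1)\ge m$. ∎

Put $h=w\min(1,\beta/2)$. Call a path $\gamma$ from $y$ to $y'$ a **shortcut** if $\tau(\gamma)\le\sigma(y'-y)-h$.

**Claim 2.** *There are $L\in\mathbb N$ and $c>0$ such that the following holds for all large $w$. If $B$ is the lattice box $[-L\ell(4w),L\ell(4w)]\times[-w,w]^{d-1}$, then $4B$ contains a shortcut with probability at least $c$.*

*Proof.* Apply Lemma 3.5 with $\rho(x)=x_1$. The box $4B$ contains a fast path with probability at least $\pi_0=(4\cdot7^d)^{-4}$.

Cut $4B$ into $8L$ blocks of length $\ell(4w)$. Call a block *slow* if every crossing of it takes time greater than $\ell(4w)+4w$. Blocks are slow independently, each with probability greater than $0.1$. For large $L$, with probability at least $1-\pi_0/2$, every run of $L-1$ consecutive blocks includes a slow one.

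On both events, consider a fast path. There are three cases.

- Its excess is at most $-h$. Then it is a shortcut for one of the functionals $x_1\pm\beta x_2$.
- Its excess is at most $h$, and it moves by more than $w$ in a coordinate $j\ge2$. Since $\beta w\ge2h$, it is a shortcut for one of $x_1\pm\beta x_j$.
- Its excess is at most $h$, and its level changes by more than $L\ell(4w)$. Then it crosses a slow block, with excess greater than $4w$ on the crossing. The part before or the part after the crossing has excess at most $-h$, and the first case applies to that part.

By symmetry, we may take $c=\pi_0/(4d)$. ∎

Fix a large multiple $R$ of $4$, to be specified below. Take $u=R^l$ and $w=Ru/4$. By Claim 1, infinitely many $l$ satisfy
$$\ell(4w)\le R^{d+3}\ell(u).$$
Restrict to these. The box $4B$ is then covered by a bounded number of translates of the lattice box $\Lambda=[0,\ell(u)-1]\times[-u,u]^{d-1}$, each by a vector in $4B$. By Claim 2 and translation invariance, there is $x\in8B$ such that $\Pi_{8w}$ contains a shortcut from $\Lambda$ to $x+\Lambda$ with probability at least some $c_R>0$.

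Choose $N$ with $(1-c_R)^N\le0.1$. Then choose an integer $M$, independent of $l$, so large that $\xi=20w(Me_1+e_2)$ satisfies
$$(N+1)\big(\mu(\xi)-\sigma(\xi)\big)\le h/4.\tag{6.1}$$
The following tubes are pairwise disjoint:
$$\Pi_u,\qquad j\xi+\Pi_{8w}\quad(1\le j\le N),\qquad(N+1)\xi+x+\Pi_u.$$

With probability at least $0.9$, some middle tube contains a shortcut from $j\xi+y$ to $j\xi+x+y'$, with $y,y'\in\Lambda$. Condition on the middle tubes and choose one. Put
$$x^*=(N+1)\xi+x+(\ell(u)-1)e_1.$$
Consider crossing the first tube from level $0$ to level $y_1$. Consider also crossing the last tube from the level of $(N+1)\xi+x+y'$ to that of $x^*$. Both lengths are less than $\ell(u)$. So, independently and with probability at least $0.9$ each, these crossings can be made in time at most their length plus $u$.

Connect $0$, the first crossing, the shortcut, the last crossing, and $x^*$ by four geodesics. Their displacements are
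$$O(u),\qquad j\xi+O(u),\qquad(N+1-j)\xi+O(u),\qquad O(u).$$
All endpoints have norm at most $w^{d+3}$ for large $l$. By Lemma 2.1, with probability tending to $1$, each geodesic has time within $o(w)$ of the $\mu$-length of its displacement. Using (6.1), we obtain
$$T(0,x^*)-\sigma(x^*)\le-h+h/4+Cu+o(w)$$
with probability at least $0.9^3-o(1)$. Here $C$ depends only on $d$ and $\mu$, so $R$ can be chosen at the outset to make $Cu\le h/4$.

Thus $T(0,x^*)<\sigma(x^*)$ with probability at least $0.7$ for large $l$. But $\mathbf E\,T(0,x^*)\ge\mu(x^*)\ge\sigma(x^*)$, so Lemma 3.1 bounds this probability by $1-e^{-1}<0.7$. Hence $\beta=0$. ∎

### 6.2 Proof of Theorem 1.6

The law of the process does not depend on how $\tau_1(\mathsf e)$ and $\tau_2(\mathsf e)$ are coupled [Bla12, Section 1.2.1]. We may therefore use a single family $\tau$. A vertex $x$ then has type 1 exactly when $T(z_0,x)<T(A_2,x)$.

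We use averaged Busemann functions, following [Hof08, DaH14]. Let $H_m=\{x:x_1=m\}$. Choose $m$ uniformly in $\{1,\dots,N\}$, independently of $\tau$, and put
$$b_N(x)=T(0,H_m)-T(x,H_m).$$
Since $|b_N(x)|\le T(0,x)$, the pairs $(\tau,b_N)$ have a subsequential limit $(\tau,b)$ in distribution. It has the following properties.

1. The traversal times and the increments of $b$ are jointly stationary. Indeed, a shift by $z$ changes the law of $m$ by at most $|z_1|/N$ in total variation.
2. We have $|b(x)-b(y)|\le T(x,y)$, because this inequality passes to the limit on each edge.
3. Every $x$ has a neighbor $y$ with $b(y)=b(x)+\tau(\{x,y\})$. This is a closed condition, and it holds for $b_N$ unless $m=x_1$.
4. We have $\mathbf Eb(e_1)=\lim_N\mathbf E\,T(0,H_N)/N=\mu(e_1)$, by telescoping and uniform integrability.

The ergodic theorem for cocycles [BD91] states that a field with stationary increments in $L^{d+1}$ satisfies $b(x)=\sigma(x)+o(|x|)$ almost surely. Here $\sigma$ is the random linear functional given by the conditional mean of the increments on the invariant $\sigma$-field.

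Property 2 gives $\sigma\le\mu$. Property 4 then gives $\sigma(e_1)=\mu(e_1)$ almost surely. By Theorem 6.1, $\sigma(x)=\mu(e_1)x_1$.

On $A_2$ we have $x_1<|x|\cos\theta$, where $\cos\theta<0$. So $\sup_{A_2}b<\infty$, while $b(je_1)\to\infty$. For some deterministic $z_0=je_1$, the event $b(z_0)>\sup_{A_2}b$ therefore has positive probability.

On this event, Property 3 gives an infinite path from $z_0$ along which $b$ strictly increases. Each vertex $x$ of the path satisfies
$$T(z_0,x)\le b(x)-b(z_0)<b(x)-\sup_{A_2}b\le T(A_2,x).$$
So species 1 survives from this $z_0$ with positive probability. By [Bla12, Theorem 1.9], the same holds from every vertex of $\operatorname{lat}\mathcal C_\theta$. ∎

## 7. Proofs of Corollary 1.4 and Theorem 1.2

*Proof of Corollary 1.4.* In each case we verify the hypotheses of Theorem 1.3.

*Part 1.* Choose $\rho_1\in\mathcal R$ minimizing the value at $e_1$. Since $\theta<\pi/2$, the set $\mathcal R$ contains functionals other than $\mu_2(e_1)x_1$. Theorem 6.1, applied to $\tau_2$, therefore gives
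$$0<\rho_1(e_1)<\mu_2(e_1).$$
In particular, $\rho_1$ is not a multiple of $x_1$.

Take the orbit of $\rho_1$ under signed permutations of the coordinates $2,\dots,d$. This orbit lies in $\mathcal R$, has rank $d$, and has average $\rho(x)=\rho_1(e_1)x_1$. For $j=1,2$ we have $\mu_j^*(\rho)=\rho_1(e_1)/\mu_j(e_1)$, so $\mu_2^*(\rho)<1$. By Lemma 5.1,
$$\operatorname{Adv}(\mathcal C_\theta)\le\mu_1^*(\rho)=\frac{\operatorname{dist}_{\mu_2}(e_1,\mathbb R^d\setminus\mathcal C_\theta)}{\mu_1(e_1)}\le\operatorname{Adv}(\mathcal C_\theta).\tag{7.1}$$
Thus the orbit is a blocking family.

*Part 2.* Here $\mu_2^*(\sigma)<\mu_1^*(\sigma)$ for all $\sigma\ne0$. By Lemma 5.1, every half-plane is wide, so a critical sector is convex. Take any blocking family. Its mean satisfies $\mu_2^*(\rho)<\mu_1^*(\rho)=1$. If the rank were $1$, all the $\rho_i$ would equal $\rho$, giving $\mu_2^*(\rho)=1$. So the rank is $2$.

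*Part 3.* The generating ball is the $\mu_2$-unit ball about a point $v$ with $\mu_1(v)=1$. Choose $\rho$ with $\rho(v)=\mu_1^*(\rho)=1$. Then $\mu_2^*(\rho)=\lambda<1$. So $\rho$ lies in the relative interior of the $(d-1)$-dimensional convex body
$$\{\sigma:\sigma(v)=1,\ \mu_2^*(\sigma)\le1\}.$$
Every relative boundary point of this body is nonnegative on the generating ball, and hence lies in $\mathcal R$. The endpoints of $d-1$ chords through $\rho$, in independent directions, form a blocking family of rank $d$ with mean $\rho$. ∎

*Proof of Theorem 1.2.* Suppose first that $\theta<\pi/2$. The computation in Part 1 above does not use criticality. It gives $\lambda_c(\theta)=\rho_1(e_1)/\mu_2(e_1)<1$, and (7.1) gives $\operatorname{Adv}(\mathcal C_\theta)=\lambda_c(\theta)/\lambda$.

Suppose next that $\theta\ge\pi/2$. Then $\mathcal C_\theta$ contains $\{x_1\ge0\}$ and has $0$ on its boundary. Hence $\lambda_c(\theta)=1$ and $\operatorname{Adv}(\mathcal C_\theta)=1/\lambda$.

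For every $\theta$, survival is therefore possible when $\lambda<\lambda_c(\theta)$, by Theorem 1.1. It is impossible when $\lambda>\lambda_c(\theta)$, by Theorem 1.5.

It remains to consider $\lambda=\lambda_c(\theta)$. If $\theta<\pi/2$, Corollary 1.4 gives extinction. If $\theta=\pi/2$, extinction follows from [DH07, Theorem 1.1(a)] and [Bla12, Theorem 1.9]. If $\theta>\pi/2$, Theorem 1.6 gives survival with positive probability. ∎

## Appendix A. Proof Omitted from the Main Text

*Proof of Lemma 3.2.* Let $F$ be the distribution function of $\tau(\mathsf e)$, and let $\Phi$ and $\varphi$ be the standard Gaussian distribution function and density. By log-concavity, $I=F'\circ F^{-1}$ is positive and concave on $(0,1)$.

Put $\psi=F^{-1}\circ\Phi$ and $u=\Phi(g)$. Then $\psi'(g)=\varphi(g)/I(u)$ is positive and locally Lipschitz. Concavity gives $-I'(u)\le I(u)/(1-u)$, so almost everywhere
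$$\psi''(g)=\psi'(g)\Big(-g-\varphi(g)\frac{I'(u)}{I(u)}\Big)\le\frac{\varphi(g)}{I(u)}\Big(\frac{\varphi(g)}{1-u}-g\Big).$$
It suffices to bound the right side from above. It is bounded on $[-1,1]$.

For $g\ge1$, we have $I(u)\ge2I(1/2)(1-u)$ and $\varphi(g)/(1-u)\le g+1/g$. So the right side is at most $1/I(1/2)$.

For $g\le-1$, we have $\varphi(g)\le2|g|u$, so the right side is at most $4g^2u/I(u)$. The function $s\mapsto s/I(s)$ is nondecreasing, $F^{-1}$ is nonnegative, and $u\le\frac12e^{-g^2/2}$. Therefore
$$F^{-1}(1/2)\ge\int_u^{1/2}\frac{ds}{I(s)}\ge\frac u{I(u)}\log\frac1{2u}\ge\frac{g^2u}{2I(u)},$$
and the right side is at most $8F^{-1}(1/2)$. ∎
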